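\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{qquestion}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cG{\mathcal G}
\newcommand\dist{\textnormal{dist}}

\begin{document}

\title{Quasimorphisms and flows in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented negatively curved $n$-manifold. We show that $\pi_1(M)$ has a quasimorphism whose coarse level sets are coarsely $(\lfloor n/2\rfloor-2)$-connected, and that this is optimal when $\chi(M)\ne0$. Thus uniform quasimorphisms, which in dimension 3 require a pseudo-Anosov flow without perfect fits, always exist when $n\ge4$. We then construct quasigeodesic flows with adapted quasimorphisms and almost no zeros. If $n\ge8$ is even and $(-1)^{n/2}\chi(M)>0$, as holds for every hyperbolic manifold, there is such a flow with exactly $|\chi(M)|$ zeros. If $n\ge7$ is odd, there is one with two zeros. No finite covers are taken.
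\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented $n$-manifold of negative curvature, with fundamental group $G$. A fibration of $M$ over the circle gives a function on $\tilde M$ with contractible level sets, and a flow without zeros along which that function steadily increases. The function is modelled on a homomorphism $G\to\Z$. There may be no such homomorphism, but $G$ always has plenty of quasimorphisms.

\begin{qquestion}
How close does $M$ come to fibering if quasimorphisms are allowed in place of homomorphisms?
\end{qquestion}

For hyperbolic 3-manifolds the answer is known. A quasimorphism is {\em uniform} if it is unbounded and its coarse level sets are coarsely connected \cite{Zippers}. It is {\em adapted} to a flow if it increases at a definite rate along the lifted flowlines, which are then quasigeodesics. Calegari--Zung \cite{CZ} show that every pseudo-Anosov flow without perfect fits has an adapted uniform quasimorphism. Calegari--Loukidou \cite{Wheels} show that every uniform quasimorphism arises in this way. These objects are scarce. A given manifold has only finitely many such flows \cite{BTZ}, and the Weeks manifold has no nonsingular quasigeodesic flow at all \cite{Calegari}.

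We show that in higher dimensions the situation is reversed. Say that a quasimorphism is {\em $k$-uniform} if its coarse level sets are coarsely $(k-1)$-connected, so that $1$-uniform means uniform. For a homomorphism onto $\Z$ this says that the kernel is of type $F_k$.

Our first main theorem (Theorem~\ref{thm:uniform}) is that $G$ has a $k$-uniform quasimorphism whenever $n\ge2k+2$. In particular {\em every closed negatively curved manifold of dimension at least $4$ has a uniform quasimorphism}. If $\chi(M)\ne0$, the bound on $k$ cannot be improved (Theorem~\ref{thm:sharp}).

\medskip

Our second main theorem (Theorem~\ref{thm:zeros}) produces flows. In even dimensions the Euler characteristic usually forces zeros. Following \cite{BM}, the best substitute for a fibration is then a {\em perfect} circle-valued Morse function, one with only $|\chi(M)|$ critical points. We prove that the quasimorphism analogue exists: {\em if $n\ge8$ is even and $(-1)^{n/2}\chi(M)>0$, then $M$ carries a flow with an adapted quasimorphism and exactly $|\chi(M)|$ zeros, all nondegenerate.} The sign condition holds for all locally symmetric spaces of negative curvature, and Hopf's conjecture predicts that it always holds. In odd dimensions $n\ge7$ we obtain, with no hypothesis, such a flow with exactly two zeros.

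Much less is known for homomorphisms. Battista--Martelli \cite{BM} found hyperbolic 4-manifolds with perfect circle-valued Morse functions, and Italiano--Martelli--Migliorini \cite{IMM} found a cusped hyperbolic 5-manifold that fibers. Llosa Isenrich--Py \cite{LIP} found kernels of type $F_{n/2-1}$ in finite covers of certain arithmetic complex hyperbolic manifolds. For virtually special groups, Kielak \cite{Kielak} and Fisher \cite{Fisher} obtain kernels of type $FP_k(\mathbb Q)$ in finite covers from the vanishing of $L^2$-Betti numbers. No such statement can hold for all negatively curved manifolds, since quaternionic hyperbolic lattices have property (T). Our theorems apply to these too. Heuer--Kielak \cite{HK} introduced a one-sided form of $1$-uniformity, together with Novikov rings of quasimorphisms.

\medskip

The first proof pushes the $k$-skeleton of $\tilde M$ to infinity along two families of geodesic rays. In $\R^{n-1}$ the $k$-skeleta of a cubical grid and of its dual are disjoint when $2k<n-1$. We steer the rays through very fine copies of these grids. A geodesic then reveals which family it belongs to and which way it is travelling, and a criterion from \cite{CZ} supplies the quasimorphism. Steering discs scale by scale under a hyperbolic system goes back to Hancock \cite{Hancock} and Przytycki \cite{Przytycki}.

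The second proof trades handles, as in the fibering theorems of Farrell \cite{Farrell} and Latour \cite{Latour}. The new point is that the quasimorphism can be changed during the argument, so as to make a suitable matrix entry invertible on one side (Lemma~\ref{lem:inverse}). This is what removes the last handles.

We do not know when the two zeros in odd dimensions can be cancelled, and we do not construct flows when $n\le6$.

\section{Uniform quasimorphisms}

\subsection{Quasimorphisms}

Throughout, $M$ is a closed connected oriented $n$-manifold with sectional curvatures in $[-b^2,-1]$. Fix $o\in\tilde M$ and write $|g|=\dist(o,go)$.

A {\em quasimorphism} is a function $\phi:G\to\R$ for which $\phi(gh)-\phi(g)-\phi(h)$ is bounded. After a bounded change we may assume that $\phi(g^{-1})=-\phi(g)$. We extend $\phi$ from the orbit of $o$ to a Lipschitz function on $\tilde M$, and fix $D$ with
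$$|\phi(gx)-\phi(g)-\phi(x)|\le D\qquad(g\in G,\ x\in\tilde M).$$
We refer to values of $\phi$ as {\em heights}.

\begin{definition}[$k$-uniform]
An unbounded quasimorphism $\phi$ is {\em $k$-uniform} if for every $C$ there is a $C'$ such that, for $j<k$, every map $S^j\to\{|\phi|\le C\}\subset\tilde M$ is null-homotopic in $\{|\phi|\le C'\}$.
\end{definition}

Translating by $G$ shows that the same then holds for the slabs $\{|\phi-L|\le C\}$, with $C'$ independent of $L$.

\begin{definition}[Adapted]
The quasimorphism $\phi$ is {\em adapted} to a family of oriented paths in $\tilde M$ if there are $c>0$ and $C$ such that $\phi(y)-\phi(x)\ge c\ell-C$ whenever a subpath of length $\ell$ runs from $x$ to $y$. It is adapted to a flow on $M$ if it is adapted to the lifted flowlines.
\end{definition}

Such paths are uniform quasigeodesics. By the Morse lemma, $\phi$ is also adapted to the geodesics with the same endpoints.

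If $\phi$ is adapted to a continuous family of unit speed rays, its average over a long window of time is strictly increasing along each ray. We can therefore stop the rays, at continuously varying times, when they have gained any continuously prescribed amount of height, up to a uniformly bounded error. We call this {\em stopping} the rays.

\subsection{Quasimorphisms from geodesics}

Let $\Psi_t$ be the geodesic flow on $UTM$, and let $\iota(v)=-v$. The {\em limit set} of a family of oriented geodesic segments or rays in $\tilde M$ consists of all limits in $UTM$ of their tangent vectors, taken at points whose distance from the ends tends to infinity. It is closed and flow-invariant. As in \cite{CZ}, such a set $\Lambda$ is {\em coherent} if $\Lambda\cap\iota\Lambda=\emptyset$.

The next lemma is a version of \cite[\S~2.6]{CZ}. We include a proof in the style of Barge--Ghys \cite{BG}.

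\begin{lemma}[Coherence]\label{lem:coherent}
A family of geodesic segments and rays has an adapted quasimorphism if and only if its limit set $\Lambda$ is coherent.
\end{lemma}
\begin{proof}
An adapted quasimorphism increases at a definite rate along every lifted geodesic of $\Lambda$. So $\Lambda$ cannot contain a geodesic together with its reverse.

Conversely, suppose that $\Lambda$ is coherent. We may assume it is nonempty. The function $\Theta(v)=\dist(v,\iota\Lambda)-\dist(v,\Lambda)$ is Lipschitz, satisfies $\Theta\circ\iota=-\Theta$, and exceeds a positive constant near $\Lambda$. The sides of a geodesic triangle are exponentially close in pairs, away from its center, and paired parts are traversed in opposite directions. Hence the integral of $\Theta$ around a triangle is uniformly bounded, and $\phi(g)=\int_{[o,go]}\Theta$ is a quasimorphism. Each member of the family stays near $\Lambda$ except within a uniformly bounded distance of its ends, so $\phi$ is adapted to the family.
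\end{proof}

\subsection{Gates}

Put $d=n-1$. If we vary the direction of a ray issuing from a fixed point, the resulting Jacobi field satisfies
\begin{equation}\label{eq:jacobi}
|J(s)|\le e^{s-t}|J(t)|\qquad(s\le t).
\end{equation}
Moreover $J'(t)=UJ(t)$, where $U$ is symmetric and $1\le U\le b+1$ for $t\ge1$.

\begin{definition}[Gate]
A {\em gate} is a compact hypersurface with boundary $\Sigma\subset UTM$, transverse to the flow, together with a $C^1$ map $\pi:\Sigma\to\R^d$ with the following property. If a ray crosses $\Sigma$ at time $t\ge1$ and we vary its direction, the variation of $\pi$ at the crossing satisfies
\begin{equation}\label{eq:gate}
C_0^{-1}|J(t)|\le|\delta\pi|\le C_0|J(t)|.
\end{equation}
Here $C_0$ is a constant, depending only on $b$, large enough for the two constructions below.
\end{definition}

{\em Ordinary gates.} Fix $v_0\in UTM$. The unit vectors near $v_0$ that are based on the hypersurface $\exp(v_0^\perp)$ form a transversal of dimension $2d$. Let $\pi$ give the normal coordinates of the base point. An ordinary gate is a small closed disc in such a transversal. If $\Sigma$ is an ordinary gate then so is $\iota\Sigma$, and we use the same coordinates on both, so that $\pi\circ\iota=\pi$.

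{\em Special gates.} Let $\gamma$ be an oriented closed geodesic, and work in the cover of $M$ corresponding to $\gamma$. Near $\gamma$, let $w(x)$ be the unit vector at $x$ that is forward asymptotic to $\gamma$. Trivialize $w^\perp$ by an orthonormal frame, and let $\pi(v)\in\R^d$ be the component of $v$ in $w^\perp$. For $0<\eta\ll\epsilon\ll1$, take the vectors $v$ close to $w$, based at distance exactly $\epsilon$ from $\gamma$, with $|\pi(v)|\le\eta$. They form a transversal that embeds in $UTM$, as close as we like to the closed orbit $\gamma$.

This is a gate. Indeed $\nabla w=-U'$ on $w^\perp$, where $1\le U'\le b$ is the shape operator of a horosphere. The crossing point moves by $O(|J|/\epsilon)$. Therefore $\delta\pi=(U+U')J+O(\eta/\epsilon)|J|$.

Gates of both kinds can be slightly enlarged. Call a finite union of disjoint gates {\em $T$-separated} if any two visits of an orbit to it are more than $T$ apart in time. This is an open condition. The following lemma adapts the topological towers of Bonatti--Crovisier \cite{BC} to our flow.

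\begin{lemma}[Towers]\label{lem:towers}
There is $\kappa=\kappa(n)$ with the following property. Let $T\ge1$, let $\Gamma\subset UTM$ be the union of the closed orbits of length at most $\kappa T$, and let $Q$ be a compact set disjoint from $\Gamma$. Then there is a $T$-separated, $\iota$-invariant union $\cG$ of ordinary gates, disjoint from $\Gamma$, whose interior meets the orbit of every point of $Q$.
\end{lemma}
\begin{proof}
Put $L=4T(2d+1)^2$ and $\kappa=3L/T$. No orbit contains both $v$ and $\iota v$. So there are ordinary gates $E_1,\dots,E_r$, disjoint from $\Gamma$ and meeting every orbit through $Q$, such that no orbit meets $E_i\cup\iota E_i$ twice within time $3L$. We build $\cG$ in $r$ steps. After step $i$, every orbit through $E_1\cup\dots\cup E_i$ will meet the interior of $\cG$.

Consider step $i$. The properties already achieved are open, so we may perturb $\partial\cG$, equivariantly under $\iota$. Meeting $\partial\cG$ is a codimension one condition on an orbit. Distinct meetings along one segment $\Psi_{[0,L]}(v)$, $v\in E_i$, occur at points which can be perturbed independently. By general position we may assume that no such segment meets $\partial\cG$ more than $2d$ times.

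Let $E'\subset E_i$ be the compact set of $v$ whose segment misses the interior of $\cG$. Divide $[0,L]$ into $2d+1$ blocks, each made of $2d+1$ intervals of length $4T$. For $v\in E'$, every block contains an interval in whose interior the orbit of $v$ misses $\cG$.

Cover $E'$ by the interiors of tiny closed discs, colored with $2d+1$ colors so that discs of the same color are disjoint. For a disc of the $c$th color, choose a point of $E'$ in it and a free interval for that point in the $c$th block. Flow the disc to the middle of this interval, and slide it slightly along orbits to make it an ordinary gate. Add these gates and their images under $\iota$ to $\cG$.

The new gates are $T$-separated from the old ones by the choice of intervals. If an orbit visits two new gates within time $T$, both visits come from the same point near $E_i\cup\iota E_i$, by the choice of $E_i$. The two discs then have different colors, and this forces the visits to be nearly $4T$ apart, a contradiction.
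\end{proof}

\subsection{Steering rays}

A unit vector field along a subset $K\subset M$ determines a $G$-invariant family of rays in $\tilde M$, one from each point of the preimage $\tilde K$.

\begin{proposition}[Steering]\label{prop:steer}
Suppose $n\ge2k+2$. There are a triangulation of $M$, and continuous unit vector fields $V^\pm$ along its $k$-skeleton $K$, whose rays have limit sets $\Lambda^\pm$ such that $\Lambda^+\cup\iota\Lambda^-$ is coherent.
\end{proposition}
\begin{proof}
{\em Choice of gates.} Choose $T\ge10$ with $C_0^2\sqrt d\,e^{5-T}<1/10$, and let $\Gamma$ be as in Lemma~\ref{lem:towers}. It consists of finitely many hyperbolic closed orbits, so it has an open neighborhood that contains no other complete orbit. Apply the lemma to the complement of this neighborhood. We get ordinary gates $\Sigma_i,\iota\Sigma_i$ such that every orbit outside $\Gamma$ crosses the interior of one of them.

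Choose the triangulation so that $K$ misses the projection of $\Gamma$ to $M$. Add a special gate for each orbit in $\Gamma$. If $\epsilon$ and $\eta$ are small enough, the whole collection is $T$-separated, and rays from $K$ cross special gates only after time $T$. Enlarge every gate three times, preserving these properties. We speak of the first (original), second, third and fourth versions of a gate.

{\em Grids.} Let $\mu>0$ be very small compared with all these choices. Let $\cA\subset\R^d$ be the $k$-skeleton of the cubical grid with vertices $\mu\Z^d$, and put $\cB=\cA+(\mu/2,\dots,\mu/2)$. A point of $\cA$ has at least $d-k$ coordinates in $\mu\Z$, and a point of $\cB$ has at least $d-k$ coordinates in $\mu/2+\mu\Z$. Since $2(d-k)>d$, we have $\dist(\cA,\cB)\ge\mu/2$.

Assign to each gate a {\em target}, either $\cA$ or $\cB$. For $V^+$, the target of $\Sigma_i$ is $\cA$ and that of $\iota\Sigma_i$ is $\cB$. For $V^-$ these are exchanged. Special gates always have target $\cB$. We construct $V=V^\pm$ so that:
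\begin{itemize}
\item[$(*)$] whenever a ray of $V$ crosses the first version of a gate at a time $t\ge2$, the value of $\pi$ is within $\mu/5$ of the target.
\end{itemize}

{\em Construction.} Start with any unit vector field along $K$, and modify it in stages $j=2,3,\dots$. At stage $j$, let $O\subset K$ be the open set of points whose current ray crosses the interior of the third version of some gate at a time in $(j-1,j+2)$. That crossing is unique and varies continuously, so $\pi$ defines a continuous map $p:O\to\R^d$. Let $F\subset O$ be the compact set of points whose ray crosses a second version at a time in $[j-\frac12,j+\frac32]$.

Since $\dim O\le k$, there is a continuous $p':O\to\R^d$ with values in the relevant target, such that $p'(x)$ lies in the smallest closed cube of the target's grid that contains $p(x)$. To see this, take the cubes of dimension greater than $k$ in decreasing order of dimension, push the map off their centers, and project radially.

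Choose a compactly supported $\beta:O\to[0,1]$ equal to $1$ on $F$. For $x\in O$, turn the ray from $x$ so that $\pi$ at the crossing moves along the straight segment from $p(x)$ to $p(x)+\beta(x)(p'(x)-p(x))$. By \eqref{eq:gate}, $\pi$ is a local diffeomorphism as a function of the direction. The segment has length at most $\mu\sqrt d$, so for small $\mu$ the crossing stays inside the fourth version. The turn is therefore well defined, and it depends continuously on $x$. By \eqref{eq:jacobi}, these modifications converge uniformly to a field $V$.

{\em Verification of $(*)$.} Suppose the final ray from $x$ crosses a first version at time $t\in[j,j+1]$. By \eqref{eq:jacobi} and the curvature bounds, the stages from $j$ onward move this ray, up to time $j+2$, by a total of $O(\mu)$, with a constant independent of $\mu$ and $j$. So the crossing persists throughout these stages, and $x\in F$ at stage $j$. After that stage $\pi$ lies in the target.

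A later stage that acts on this same crossing keeps $\pi$ in the target, since it moves $\pi$ within a cube of the $k$-skeleton. Any other stage $j'>j$ that turns this ray acts on a later crossing. It has $j'\ge t+T-3$, and it comes after all stages of the previous kind. By \eqref{eq:jacobi} and \eqref{eq:gate} it changes our value of $\pi$ by at most $C_0^2\mu\sqrt d\,e^{t-j'+3/2}$. These amounts sum to less than $\mu/5$.

{\em Coherence.} Suppose a ray from $K$ follows an orbit of $\Gamma$ for a very long time. It enters the $\epsilon$-tube about that geodesic in a direction very close to $w$, so it crosses the special gate with $|\pi|<\mu/4$. This contradicts $(*)$, because $\dist(0,\cB)\ge\mu/2$. Thus $\Lambda=\Lambda^+\cup\iota\Lambda^-$ is disjoint from $\Gamma$.

Passing to limits in $(*)$, an orbit of $\Lambda$ can cross the interior of $\Sigma_i$ only with $\pi$ within $\mu/5$ of $\cA$. It can cross the interior of $\iota\Sigma_i$ only with $\pi$ within $\mu/5$ of $\cB$. Every orbit of $\Lambda$ makes one of these crossings. Its reverse makes the other with the same value of $\pi$, and so does not lie in $\Lambda$.
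\end{proof}

\subsection{Proof of the first main theorem}

\begin{theorem}[Uniform quasimorphisms]\label{thm:uniform}
Let $M$ be a closed oriented negatively curved $n$-manifold. If $n\ge2k+2$, then $\pi_1(M)$ has a $k$-uniform quasimorphism. In particular it has a uniform quasimorphism if $n\ge4$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:steer} and Lemma~\ref{lem:coherent}, there is a quasimorphism $\phi$ adapted to the rays of $V^+$ such that $-\phi$ is adapted to the rays of $V^-$.

Let $j<k$, and consider a $j$-sphere in $\{|\phi|\le C\}$. Homotope it into $\tilde K$ within $\{|\phi|\le C_1\}$, where $C_1$ depends only on $C$. Since $\tilde K$ is $(k-1)$-connected, the sphere bounds a disc in $\tilde K$. Move each point $x$ of the disc with $\phi(x)<-C_1$ along its $V^+$ ray, stopping when it has gained height $-C_1-\phi(x)$. Treat the points with $\phi(x)>C_1$ symmetrically, using $V^-$. This is continuous and fixes the boundary sphere. It carries the disc into $\{|\phi|\le C'\}$, with $C'$ depending only on $C$.
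\end{proof}

\section{Novikov rings}

\subsection{Directed series}

We use a subring of the Novikov ring of \cite{HK} whose elements are easy to follow when $\phi$ is changed.

\begin{definition}[Directed]
A set $S\subset G$ is {\em directed} by $\phi$ if $\phi$ is adapted to the segments $[o,go]$, $g\in S$. Let $R_\phi$ be the set of formal sums $\sum a_gg$, with $a_g\in\Z$, whose support is directed by $\phi$. We call the elements of the support the {\em terms} of the sum.
\end{definition}

A directed set has only finitely many elements below any given height. If $S$ and $S'$ are directed, then $\phi$ is adapted to the broken geodesics $[o,go]\cup[go,gg'o]$ with $g\in S$ and $g'\in S'$. So $SS'$ is directed, and $R_\phi$ is a ring containing $\Z G$. Inversion in $G$ gives an anti-isomorphism $R_{-\phi}\to R_\phi$.

To {\em truncate} an element is to discard its terms above some height. When an element is multiplied by fixed elements of $R_\phi$, the error caused by truncation can be made to consist of arbitrarily high terms.

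Let $B$ be a square matrix over $R_\phi$. A {\em route} of $B$ is a sequence $g_1,\dots,g_r$, where $g_l$ is a term of $B_{i_{l-1}i_l}$ for some indices $i_0,\dots,i_r$. Call $B$ {\em positive} if there are $c>0$ and $C$ such that
$$\phi(g_1\cdots g_r)\ge c\,(r+|g_1|+\dots+|g_r|)-C$$
for all routes. Then $\phi$ is adapted to the corresponding broken geodesics. So the products of routes form a directed set, and $I+B$ has the inverse $\sum(-B)^r$ over $R_\phi$.

If all terms of $B$ have height at least $D+1$, then $B$ is positive. A positive matrix stays positive for any other quasimorphism that directs its terms and the products of its routes.

The coefficient of the identity is a trace on $R_\phi$. Consequently
\begin{equation}\label{eq:rank}
R_\phi^r\cong R_\phi^s\quad\text{implies}\quad r=s.
\end{equation}

\subsection{Homology}

Let $C_*$ be the cellular chain complex of $\tilde M$ for a cell or handle decomposition of $M$. It is a complex of free left $\Z G$-modules.

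\begin{lemma}[Vanishing]\label{lem:vanish}
If $\phi$ is $k$-uniform, then $H_j(R_{\pm\phi}\otimes C_*)=0$ for $j\le k$.
\end{lemma}
\begin{proof}
Since $-\phi$ is also $k$-uniform, we treat only $\phi$. Given $L$, we build an equivariant cellular self-map $F$ of the $k$-skeleton of $\tilde M$ that raises height by $L$, up to an error independent of $L$. Send a chosen lift of each vertex to a translate of height about $L$. Inductively, the boundary of a chosen lift of a $j$-cell is sent into a slab about height $L$ whose width is independent of $L$. Fill it in a wider slab, using $k$-uniformity.

For large $L$, all terms of the matrices of $F$ have height at least $D+1$. So $1-F$ is invertible over $R_\phi$ in degrees at most $k$. As $\tilde M$ is contractible, $F$ is equivariantly homotopic to the inclusion, and $1-F=\partial h+h\partial$ in these degrees. Every cycle $z$ of degree at most $k$ is $(1-F)z'$ for a cycle $z'$, and then $z=\partial hz'$.
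\end{proof}

\begin{theorem}[Sharpness]\label{thm:sharp}
If $n=2m$ and $\chi(M)\ne0$, then no quasimorphism on $\pi_1(M)$ is $m$-uniform.
\end{theorem}
\begin{proof}
Suppose $\phi$ is $m$-uniform. By Lemma~\ref{lem:vanish}, $R_\phi\otimes C_*$ is exact in degrees at most $m$. The same holds over $R_{-\phi}$ for the dual handle decomposition. A complex of free modules that is exact from degree $0$ up to degree $m$ has a contraction in these degrees. Taking the conjugate transpose of this contraction shows that $R_\phi\otimes C_*$ is also exact in degrees at least $m$. Its even and odd parts are therefore isomorphic, and \eqref{eq:rank} gives $\chi(M)=0$.
\end{proof}

\subsection{One-sided inverses}

The {\em content} of a series is the greatest common divisor of its coefficients. The next lemma is reminiscent of Cuntz's purely infinite algebras \cite{Cuntz}, in which every nonzero $a$ satisfies $xay=1$ for some $x$ and $y$. It has no analogue for homomorphisms.

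\begin{lemma}[One-sided inverses]\label{lem:inverse}
Let $S$ be directed by $\phi$, and let $a,a'\in R_\phi$, where $a$ has content one. There are a quasimorphism $\phi'$ directing $S$ and the supports of $a$ and $a'$, and elements $y\in\Z G$ and $x,x'\in R_{\phi'}$, such that
$$x(a'+ay)=x'(a'+ay)=1$$
and $(x-x')a$ has content one.
\end{lemma}
\begin{proof}
Enlarge $S$ to contain the supports of $a$ and $a'$. Multiplying both elements on the left by a suitable element of $\Z G$, and enlarging $S$ again, we may assume that the identity has coefficient $1$ in $a$.

Let $\Lambda$ be the limit set of the segments $[o,go]$, $g\in S$. It is coherent and $UTM$ is connected, so the invariant open set $UTM-(\Lambda\cup\iota\Lambda)$ is nonempty. Choose in it three primitive closed geodesics, distinct as unoriented curves. The segments of $S$ follow their lifts for only a bounded time.

Only finitely many elements of $S$ are conjugate to nontrivial powers of these geodesics. Indeed, if the axis of $g$ is far from $o$, then the two ends of $[o,go]$ run along the same long path of $M$ in opposite directions, which coherence forbids. If the axis is near $o$, the power is bounded. So we can represent the geodesics by elements $\gamma_i$, $i\in\Z/3$, none of whose nontrivial powers lie in $S$.

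For large $L$ put $u_i=\gamma_i^L$ and $y=u_0+u_1+u_2$. Define a $3\times3$ matrix by
$$B_{ij}=u_{i+1}^{-1}\,a\,u_j-\delta_{j,i+1}+\delta_{j,0}\,u_{i+1}^{-1}a'.$$
Then
\begin{equation}\label{eq:rowsum}
u_{i+1}^{-1}(a'+ay)=1+\sum_jB_{ij}.
\end{equation}

Call the elements $u_i^{\pm1}$ {\em legs}. A product along a route of $B$ is a word in legs and elements of $S$, in which consecutive legs are separated by at most one element of $S$. It obeys two rules.
\begin{enumerate}
\item A leg $u_j$, unless it ends the word, is followed immediately by $u_{j+1}^{-1}$.
\item The subword $u_j^{-1}\cdot1\cdot u_j$ does not occur.
\end{enumerate}
Let $S'$ be the set of values of all such words.

The broken geodesic spelled by such a word backtracks by an amount bounded independently of $L$. A leg has bounded overlap with an element of $S$. Two consecutive legs, separated by one of the finitely many short elements of $S$ or by nothing, have bounded overlap unless they run along the same axis in opposite directions. That would require a subword $u_j^{-1}gu_j$ with $g\in\langle\gamma_j\rangle\cap S$, which is excluded by (2). So for large $L$ these broken geodesics are uniform quasigeodesics. The geodesic with the same endpoints follows each leg except within a bounded distance of its ends.

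We claim that the limit set $\Lambda'$ of $S\cup S'$ is coherent. A {\em run} in a geodesic is a stretch which follows a lift of some $\gamma_i$ for at least half the length of the shortest leg. For large $L$, runs occur only along legs. By (1), in a geodesic of $\Lambda'$ every forward run along $\gamma_j$ comes to an end and is followed at once by a backward run along $\gamma_{j+1}$. In the reversed geodesic this becomes a forward run along $\gamma_{j+1}$ followed at once by a backward run along $\gamma_j$. Since $j\ne j+2$ in $\Z/3$, the reversed geodesic is not in $\Lambda'$. Thus if a geodesic and its reverse both lie in $\Lambda'$, neither has a run. Both then lie in $\Lambda$, which is impossible. This proves the claim.

By Lemma~\ref{lem:coherent}, some $\phi'$ directs $S\cup S'$. Since routes spell quasigeodesics, $B$ is positive for $\phi'$. Define
$$x_i=\sum_j\big((I+B)^{-1}\big)_{ij}\,u_{j+1}^{-1}.$$
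By \eqref{eq:rowsum}, $x_i(a'+ay)=1$.

The series $x_ia$ is a sum of words beginning with $u_{i+1}^{-1}$. Words with two or more legs are too long to equal their first leg, so $u_1^{-1}$ has coefficient $1$ in $x_0a$. It has coefficient $0$ in $x_1a$, whose terms all begin with a run along $\gamma_2$. Take $x=x_0$ and $x'=x_1$.
\end{proof}

\subsection{Positive blocks}

Matrices act on row vectors from the right. Row operations add left multiples of rows, and column operations add right multiples of columns. We also allow rows and columns to be reordered.

\begin{proposition}[Positive blocks]\label{prop:blocks}
Let $A$ be an $r\times s$ matrix over $\Z G$, and let $S$ be directed by $\phi$.
\begin{enumerate}
\item Suppose $r>s$ and $A:R_\phi^r\to R_\phi^s$ is onto. Then there are a quasimorphism $\phi'$ directing $S$, and row operations over $\Z G$, after which $A$ has an $s\times s$ block $I+B$ with $B$ positive for $\phi'$.
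\item Suppose $r=s$ and some entry of $A$ equals $1$. Then the same holds with an $(s-1)\times(s-1)$ block, using row and column operations.
\end{enumerate}
\end{proposition}
\begin{proof}
We enlarge the block by one row and one column at a time. Whenever we change $\phi$, we first add to $S$ the routes of the current block and the supports of the finitely many series in use. Positivity, and all identities among these series, then survive the change.

Suppose the current block $I+B$ has size $i$. Let $A'$ be its Schur complement, an $(r-i)\times(s-i)$ matrix over $R_\phi$. Operations on the remaining rows and columns of $A$ induce the same operations on $A'$.

{\em Enlarging the block.} Suppose that adding $R_\phi$-multiples of other rows to some row of $A'$ makes one of its entries equal to $1$. Perform the corresponding operations on $A$, and also subtract multiples of the first $i$ rows to clear the first $i$ entries of that row. Now truncate all the multipliers. We obtain operations over $\Z G$ which make the relevant $i+1$ entries of the row equal to $(0,\dots,0,1)$, up to terms of height at least $N$. Here $N$ is as large as we please, and the first $i$ rows are unchanged.

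The enlarged block is positive for large $N$. Indeed, a route breaks into three kinds of pieces. There are routes of $B$, which gain height linearly up to a fixed loss. There are terms from the old rows in the new column, which form a fixed finite set. Each of these, unless it ends the route, is followed by a term from the new row, and that has height at least $N$.

{\em Case (1).} The matrix $A'$ is onto. By \eqref{eq:rank} it has a nonzero kernel vector $z$. Divide $z$ by the greatest common divisor of all its coefficients. The coefficient vectors of $z$ then generate a subgroup of $\Z^{r-i}$ that contains a primitive vector. So, after multiplying $z$ on the left by an element of $\Z G$, we may assume that its vector of identity coefficients is primitive. After integer row operations, we may assume that the coordinate $z_1$ has identity coefficient $1$.

Apply Lemma~\ref{lem:inverse} with $a=z_1$ and $a'=0$. After changing $\phi$ and replacing $z$ by $xz$, we have $z_1y=1$. Subtracting $\lambda$ times row $2$ from row $1$ replaces $z_2$ by $z_2+z_1\lambda$. Take for $\lambda$ a truncation of $y(1-z_2)$. Then the new $z_2$ is $1$ plus terms of height at least $D+1$, and so is a unit.

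Row $2$ of $A'$ is now a combination of the other rows, and hence the other rows already span $R_\phi^{s-i}$. By adding multiples of them we can make an entry of row $2$ equal to $1$. So the block can be enlarged, and this continues until $i=s$.

{\em Case (2).} We maintain the property that some entry $a$ of $A'$ has content one. While $s-i\ge2$, choose a $2\times2$ submatrix
$$\begin{pmatrix}*&*\\ a'&a\end{pmatrix}.$$
Apply Lemma~\ref{lem:inverse}, and add the second column times $y$ to the first. The submatrix becomes
$$\begin{pmatrix}\alpha&*\\ c&a\end{pmatrix},\qquad xc=x'c=1.$$
Adding $(1-\alpha)x$ times the second row to the first makes the upper left entry $1$, so the block can be enlarged.

In the new Schur complement, $a$ is replaced by $a-c\nu$ for some $\nu\in R_\phi$. Since $(x-x')(a-c\nu)=(x-x')a$, this entry again has content one. We continue until $i=s-1$.
\end{proof}

\section{Counting zeros}

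\subsection{Matchings}

Take a Morse function on $M$ whose critical values are ordered by index, together with a generic descending gradient-like field $Y$. We identify critical points with handles, and write $W_j$ for the union of the handles of index at most $j$. Choose a lift $\tilde p$ of each critical point $p$. If $p$ and $q$ have indices $j+1$ and $j$, a flowline from $\tilde p$ to $g\tilde q$ is a {\em connection} with {\em label} $g$. Signed counts of connections give the matrices of $C_*$.

We use two classical facts; see \cite[\S\S~6--7]{Milnor}, and \cite{Kervaire} for coefficients in $\Z G$.
\begin{itemize}
\item {\em Handle slides.} For $2\le j\le n-2$, adding a $\Z G$-multiple of one basis element of $C_j$ to another is realized by sliding $j$-handles. If we slide only among a given set of $j$-handles, we may place the remaining $j$-handles below them and keep their downward connections. Alternatively, we may place them above and keep their upward connections.
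\item {\em The Whitney trick.} For $3\le j\le n-4$, the attaching spheres of the $(j+1)$-handles can be isotoped in $\partial W_j$ so that each number of connections with a given label is the absolute value of the corresponding coefficient. Connections between other indices are unchanged.
\end{itemize}

\begin{definition}[Matching]
A {\em matching} is a set of disjoint pairs $(p_i,q_i)$ of critical points, each with a distinguished connection from $p_i$ to $q_i$. We choose lifts so that these have label $1$. A {\em route} is a sequence of undistinguished connections
$$p_{i_0}\to q_{i_1},\quad p_{i_1}\to q_{i_2},\quad\dots,\quad p_{i_{r-1}}\to q_{i_r}.$$
The matching is {\em positive} if there are $c>0$ and $C$ such that the labels of every route satisfy $\phi(g_1\cdots g_r)\ge cr-C$.
\end{definition}

All the $q_i$ in a route have the same index, so positivity can be checked one index at a time. It is preserved if we turn the Morse function upside down and replace $\phi$ by $-\phi$. For a positive matching, the block of the boundary matrix from the $p_i$ of index $j+1$ to the $q_i$ of index $j$ is invertible over $R_\phi$.

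\begin{lemma}[Cancellation]\label{lem:cancel}
Given a positive matching, there is a vector field $X$ whose zeros are the unmatched critical points, and to whose flow $\phi$ is adapted. It equals $Y$ outside small neighborhoods of the distinguished connections. The same holds for the forward flow on a sublevel set, if the matching is contained in that set.
\end{lemma}
\begin{proof}
Choose small disjoint neighborhoods $U_i$ of the closures of the distinguished connections. Apply the local construction in the proof of Milnor's cancellation theorem \cite[Theorem~5.4]{Milnor} to each pair. After a preliminary adjustment that changes no other connection, it alters $Y$ inside an arbitrarily small neighborhood $U_i'\subset U_i$. It removes the two zeros, and every orbit of the new field $X$ leaves $U_i$ in bounded time.

Flowlines of $Y$ have uniformly bounded length. So by compactness, if the $U_i'$ are small enough, the following holds in $\tilde M$. A segment of $Y$ that starts in a lift of $U_i'$, leaves the corresponding lift of $U_i$, and ends in a lift of $U_l'$ determines a possibly broken flowline. This flowline runs from the corresponding lift of $p_i$ or $q_i$ to that of $p_l$ or $q_l$, and it is not the distinguished connection.

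Index strictly decreases along flowlines of $Y$. Hence the index of $q_l$ is at most that of $q_i$, and equality forces the flowline to be an undistinguished connection from $p_i$ to $q_l$.

It follows that any orbit segment of $X$ can be cut into at most $n$ pieces that follow routes, and at most $n+1$ pieces of bounded length. A piece that follows a route of $r$ connections has length $O(r+1)$, and it gains height at least $cr$ minus a constant.
\end{proof}

\subsection{The outer handles}

\begin{lemma}[Trading]\label{lem:trade}
Let $\phi$ be $k$-uniform, where $2k+3\le n$. There is a Morse function with a positive matching that includes every critical point of index at most $k$ or at least $n-k$. Each pair of the matching contains such a critical point.
\end{lemma}
\begin{proof}
Let $0\le j\le k$, and suppose that all handles of index less than $j$ are matched. Let $E$ be the set of unmatched $j$-handles. Let $W'$ be the union of $W_{j-1}$ and the matched $j$-handles, and regard the handles of $E$ as attached to $W'$. Fix $q\in E$.

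We first find a map $S^j\to\tilde W_j$ that crosses the cocore of $\tilde q$ once, and otherwise crosses cocores of lifts of handles in $E$ only at very great height. For $j=0$, take $\tilde q$ and a high translate of it.

For $j>0$, Lemma~\ref{lem:cancel} gives a forward flow on $W'$ without zeros, to which $\phi$ is adapted. Flow the attaching sphere of $\tilde q$ along it, stopping at a large height $L$. By $k$-uniformity, the resulting sphere bounds a disc in a slab about height $L$ whose width is independent of $L$. Push this disc into $\tilde W_j$ along $Y$, which moves it a bounded distance. The core of $\tilde q$, the track of the flow, and this disc together form the required sphere.

Project the sphere to $M$ and perturb it off the descending manifolds of $W_j$, which have dimension at most $j$. Then flow it up to $\partial W_j$. This preserves its intersections with the ascending manifolds of the $j$-handles. Since $2j<n-1$, we may assume that it is embedded and misses the attaching spheres of the $(j+1)$-handles. It therefore lies in $\partial W_{j+1}$.

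The pair $(W_{j+1},\partial W_{j+1})$ is $(n-j-2)$-connected, and $n-j-2\ge j+1$. So the preimage of $\partial W_{j+1}$ in $\tilde M$ is $j$-connected, as $\tilde W_{j+1}$ is, and the lifted sphere is null-homotopic there. Since $2j+1<n-1$, a generic homotopy to a small standard sphere projects to an isotopy in $\partial W_{j+1}$.

We can therefore create a cancelling pair of handles of indices $j+1$ and $j+2$, the first of which, $p$, is attached along our sphere. Match $p$ with $q$, and do this for every $q\in E$. The undistinguished connections from the new handles $p$ to $E$ all have labels of height at least $D+1$. So the matching is still positive.

After stage $k$, turn the Morse function upside down and repeat with $-\phi$. These changes take place above the handles of index $n-k-2\ge k+1$, so they do not disturb the pairs already made.
\end{proof}

\begin{lemma}[Spanning]\label{lem:span}
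Suppose that $\phi$ is $j$-uniform, and that a positive matching includes all handles of index less than $j$. Let $E$ be the set of $j$-handles not matched with $(j-1)$-handles. Then the boundary map followed by projection, $R_\phi\otimes C_{j+1}\to R_\phi^E$, is onto.
\end{lemma}
\begin{proof}
Let $q\in E$. The matched block from degree $j$ to degree $j-1$ is invertible. So there is a combination $e$ of the $j$-handles outside $E$ such that $\partial(q+e)$ involves none of their partners. Then $\partial(q+e)$ is a cycle supported on the $(j-1)$-handles that are matched with $(j-2)$-handles. It vanishes, because the next matched block is also invertible. By Lemma~\ref{lem:vanish}, $q+e$ is a boundary.
\end{proof}

\subsection{Proof of the second main theorem}

\begin{theorem}[Counting zeros]\label{thm:zeros}
Let $M$ be a closed oriented negatively curved manifold of dimension $n\ge7$.
\begin{enumerate}
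\item Suppose $n=2m$ and $(-1)^m\chi(M)>0$. Then $M$ has a smooth vector field with exactly $|\chi(M)|$ zeros, all hyperbolic of index $m$, and a quasimorphism adapted to its flow.
\item Suppose $n=2m+1$. Then $M$ has a smooth vector field with exactly two zeros, hyperbolic of indices $m$ and $m+1$, and a quasimorphism adapted to its flow.
\end{enumerate}
In both cases the lifted flowlines, parameterized by arc length, are uniform quasigeodesics.
\end{theorem}
\begin{proof}
In both cases Theorem~\ref{thm:uniform} gives an $(m-1)$-uniform quasimorphism $\phi$. By Lemma~\ref{lem:cancel}, it is enough to find a matching which is positive for some quasimorphism and leaves the stated critical points unmatched.

\medskip

{\em The even case.} Here $m\ge4$. Lemma~\ref{lem:trade} with $k=m-2$ leaves unmatched handles only in indices $m-1$, $m$ and $m+1$.

We first remove those of index $m+1$. Turn the Morse function upside down and use $-\phi$, so that they become a set $E$ of $(m-1)$-handles. For each $q\in E$, Lemma~\ref{lem:span} and truncation give a finite $m$-chain whose boundary, projected to $E$, is $q$ plus terms of height at least $D+1$. Create a trivial cancelling pair of indices $m$ and $m+1$. Slide the new $m$-handle over the old ones until it has the same boundary as that chain. Apply the Whitney trick, and match the new handle with $q$. The matching remains positive.

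Turn the function right way up again. The unmatched handles now consist of $r$ handles of index $m$ and $s$ handles of index $m-1$, where
$$r-s=(-1)^m\chi(M)>0.$$
Let $A$ be the $r\times s$ boundary matrix between them. By Lemma~\ref{lem:span}, the rows of all the $m$-handles span $R_\phi^s$. The matched $m$-handles are paired with $(m+1)$-handles through an invertible block. So the relation $\partial\partial=0$ expresses their rows in terms of the rows of $A$. Hence $A$ is onto.

Apply Proposition~\ref{prop:blocks}(1), taking for $S$ the products of labels along routes of the present matching. That matching stays positive for the new quasimorphism $\phi'$. Realize the row operations by sliding the unmatched $m$-handles over one another, with the matched ones placed above them. Then apply the Whitney trick between indices $m-1$ and $m$. No connection that occurs in a route of the old matching is changed.

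The block $I+B$ now describes the actual connections between $s$ of the $m$-handles and the $s$ unmatched $(m-1)$-handles. Positivity of $B$ implies that the identity is not a term of any diagonal entry of $B$. So each diagonal entry of $I+B$ supplies exactly one connection with label $1$. Match along these connections. The enlarged matching is positive for $\phi'$, and it leaves $r-s=|\chi(M)|$ handles, all of index $m$.

\medskip

{\em The odd case.} Here $m\ge3$. Lemma~\ref{lem:trade} with $k=m-1$ leaves unmatched handles only in indices $m$ and $m+1$. There are equally many of each, since $\chi(M)=0$. Create one more cancelling pair in these indices, so that the square boundary matrix $A$ between the unmatched handles has an entry equal to $1$.

Apply Proposition~\ref{prop:blocks}(2), with $S$ as before. Realize the operations by sliding unmatched handles over one another, with the matched $m$-handles placed below them and the matched $(m+1)$-handles above. Apply the Whitney trick between indices $m$ and $m+1$, and match along the diagonal of the block. This gives a matching that is positive for $\phi'$ and leaves one handle of each index.
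\end{proof}

\begin{remark}
By the Poincar\'e--Hopf theorem, the count in (1) is the least possible for a vector field with nondegenerate zeros. The sign hypothesis cannot simply be dropped from the argument, since a field whose zeros all have index $m$ forces $(-1)^m\chi(M)\ge0$. It enters exactly once, through the kernel vector in Proposition~\ref{prop:blocks}(1).

In odd dimensions the matrix is square, and we have no such vector. Proposition~\ref{prop:steer} also stops one step short, since the $m$-skeleta of dual grids in $\R^{2m}$ intersect. For $n=3$ this obstruction is real, by \cite{Wheels} and \cite{Calegari}. We do not know whether it is real in higher odd dimensions.
\end{remark}

\end{document}
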